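# The finite basis problem for finite semigroups is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no algorithm decides whether a finite semigroup has a finite basis of identities. More precisely, the problem is $\Sigma^0_2$-complete, and it remains so for the Dilworth–Perkins monoids of single words. This settles Tarski's finite basis problem for semigroups and for monoids. It also answers M. Sapir's question on finitely based sets of words.

## 1. Introduction

An algebra is *finitely based* (FB) if all its identities follow from finitely many of them. Tarski asked whether this property of a finite algebra is decidable. McKenzie [8] proved that it is not, and Willard [18] gave a second proof.

The problem has remained open for semigroups; see [16, 17] and, for its status in 2026, [19, 20]. The collection [19, §2] calls it "probably the most famous and intriguing open problem in the theory of semigroup varieties". McKenzie showed that the FB and the inherently nonfinitely based finite algebras are recursively inseparable. That approach cannot work for semigroups, because the inherently nonfinitely based finite semigroups form a recursive set (M. Sapir [11]).

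For a set $W$ of words, let $M(W)$ be the Rees quotient of the free monoid by the ideal of words that are not factors of words in $W$. Perkins [9] used this construction for one of the first nonfinitely based finite semigroups. M. Sapir asked whether the finite sets $W$ with $M(W)$ finitely based form a recursive set (see [16] and [13, Question 1]).

The best previous results known to me are the following.

- The FB semigroups of order at most six are classified (see Lee and Zhang [7]).
- The FB property of $M(\{w\})$ is decidable for words $w$ in which at most two letters occur more than once (O. Sapir [13]).
- The FB property is undecidable for semigroup varieties given by recursive systems of identities (Popov [10]). The input there is not a finite semigroup.

We prove the following.

**Theorem 1.** *Each of the following sets is $\Sigma^0_2$-complete under many-one reductions:*

1. *the set of finitely based finite semigroups, given by their multiplication tables;*
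2. *the set of finite sets $W$ of words over a fixed ten-letter alphabet such that $M(W)$ is finitely based;*
3. *the set of words $w$ such that $M(\{w\})$ is finitely based.*

*In particular, neither these sets nor their complements are recursively enumerable.*

Thus the problem is undecidable already for finite nilpotent semigroups with an identity element adjoined, and hence for finite $J$-trivial monoids.

**Corollary 2.** *(a) There is no computable function $F$ such that every FB semigroup of order $n$ has a basis whose identities involve at most $F(n)$ letters each.*

*(b) It is undecidable whether a given finite set of identities is a basis of a given finite monoid.*

**Method.** We use the language of $\tau$-terms from O. Sapir's paper [15], which builds on [14] and on Jackson's isoterm criterion [5, Lemma 3.3]. For an equivalence $\tau$ on words, a word $u$ is a *$\tau$-term* for a monoid $M$ if $M\models u\approx v$ implies $u\mathrel\tau v$. When $\tau$ is equality, $u$ is called an *isoterm*. In [15], a variety given by an infinite list of identities is shown to be generated by a finite Rees quotient built from its short $\tau$-terms. Absence of a finite basis is proved there by finding a $\tau$-class that identities in few letters cannot leave.

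Our argument is similar in outline, with an infinite list of identities that depends on a Turing machine. The short isoterms give a finite generator, and a nontrivial $\tau$ controls the long words. Words encode graphs with a two-valued switch at each vertex. The switches along a directed cycle must change value simultaneously, so a finite basis exists exactly when the permitted cycles have bounded length.

The hardness proof uses only the standard fact that the set of indices of finite recursively enumerable sets is $\Sigma^0_2$-complete [3]. The upper bound for arbitrary semigroups uses a theorem of M. Sapir, stated in Section 7.

## 2. Conventions and an auxiliary problem

For a word $u$ and a set $Y$ of letters, the *restriction* $u|Y$ is obtained by deleting all letters outside $Y$. A word is determined by its restrictions to pairs of letters.

We work with monoid identities, so substitutions may erase letters. A derivation from a set $\Phi$ of identities is a sequence of steps $s\theta(p)s'\to s\theta(q)s'$, where $\theta$ is a substitution and $p\approx q$ or $q\approx p$ belongs to $\Phi$.

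For nonempty $W$, both sides of any identity of $M(W)$ contain the same letters. A semigroup basis of $M(W)$ is therefore a monoid basis. Conversely, closing a monoid basis under deletion of letters, and discarding $1\approx1$, gives a semigroup basis. So the FB property of $M(W)$ does not depend on the signature.

A *diagram* with colours $1,\dots,d$, where $d\ge1$, is a finite linearly ordered set with irreflexive binary relations $\to_1,\dots,\to_d$. Subdiagrams are always induced. A diagram is *connected* if it is connected when colours and directions are ignored. It is a *network* if each vertex lies on at most one edge of each colour.

A *specification* $(d,L,\mathcal F)$ consists of the number $d$, a set $L\subseteq\{1,\dots,d\}$ of *link colours*, and a finite set $\mathcal F$ of connected diagrams with at most five vertices. We use three further terms.

- A network is *legal* if none of its subdiagrams is isomorphic to a member of $\mathcal F$.
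- A network is *strong* if its vertices and its edges of link colours form a strongly connected digraph.
- The specification is *bounded* if the sizes of its legal strong networks are bounded.

Sections 3–5 prove the following theorem. Section 6 shows that boundedness is $\Sigma^0_2$-hard.

**Theorem 3.** *From a specification one can compute a finite set $W$ of words over a ten-letter alphabet, and a word $w$, such that each of $M(W)$ and $M(\{w\})$ is FB if and only if the specification is bounded.*

## 3. The local structure of words

Fix a specification $(d,L,\mathcal F)$ and put $k=2d+2$. A word is *limited* if no letter occurs in it more than $k$ times. All definitions in this section refer to a limited word $u$.

A letter is *full* if it occurs exactly $k$ times. For $1\le c\le d$, the *$c$-arc* of a full letter is the pair formed by its occurrences number $2c+1$ and $2c+2$. Distinct full letters $x,y$ *$c$-cross* if their $c$-arcs interleave as $xyxy$ or $yxyx$. They *cross* if they $c$-cross for some $c$. *Distance* always refers to the crossing graph on the full letters.

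### Bundles

A *bundle* is a nonempty set $B$ of full letters with two properties. First, for each $i$ the $i$th occurrences of the letters of $B$ occupy consecutive positions, forming a factor $B_i$. Second, there are possibly empty words $P,Q$, called the *strands*, such that
$$B_1\in\{PQ,\,QP\},\qquad B_2=QP,\qquad B_3=\dots=B_k=PQ.$$

The bundle is *proper* if both strands are nonempty. In that case $B_2$ and $B_3$ determine $P$ and $Q$. The *value* of a proper bundle is $0$ if $B_1=PQ$ and $1$ if $B_1=QP$. A proper bundle with a given unordered pair of strands has four possible *settings*: one chooses which strand is $P$, and one chooses the value.

Distinct letters $x,y$ are *mates* if $\{x,y\}$ is a bundle of $u|\{x,y\}$. They form a *couple* if this bundle is proper, and then the couple has a value and a setting. Mates $c$-cross for every $c$. Let $[x]$ consist of $x$ and its mates.

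Any two letters of a bundle are mates. They form a couple exactly when they lie in different strands, and the couple then has the value of the bundle. The four settings of a proper bundle give four different settings of each of its couples. Because each $B_i$ is a factor, we also have:

**(1)** If $B$ is a bundle and $z\notin B$, then the words $u|\{x,z\}$ with $x\in B$ differ only in the name of $x$.

### Sites

A *$c$-site* is an interval of positions of the form
$$A_{2c+1}A_{2c+2}\qquad\text{or}\qquad A_{2c+1}B_{2c+1}A_{2c+2}B_{2c+2}.$$
Here $A$ and $B$ are disjoint bundles, and no letter of $A$ is a mate of a letter of $B$.

A $c$-site consists of the $c$-arcs of its letters and spells the square of a word with distinct letters. So its letters pairwise $c$-cross. Any letter that $c$-crosses one of them has an occurrence inside the site. Consequently:

**(2)** If $x$ is a letter of a $c$-site, then the letters of that site are exactly $x$ and the letters that $c$-cross $x$. The bundle of the site that contains $x$ is $[x]$.

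A full letter is *regular* if it is a letter of a $c$-site for every colour $c$.

### Faults and free letters

Write $x\to_c y$ if $x,y$ are distinct full letters, are not mates, and their $c$-arcs interleave as $xyxy$. A set $Y$ of full letters, no two of which are mates, then becomes a diagram $D_u(Y)$, ordered by first occurrences.

A *fault* is a set of one of the following two kinds.

- A *flaw* is a set $Y$ as above for which $D_u(Y)$ is isomorphic to a member of $\mathcal F$.
- A *conflict* is a set $\{x,x',y,y'\}$ such that $\{x,x'\}$ is a couple of value $1$, $\{y,y'\}$ is a couple of value $0$, and $x\to_c y$ for some $c\in L$.

A fault has at most five letters and is connected in the crossing graph. Whether $Y$ is a fault depends only on $u|Y$.

A full letter $x$ is *free* if it belongs to no fault and every letter within distance $5$ of $x$, including $x$ itself, is regular. A word is *rigid* if it is limited and has no couple consisting of two free letters.

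### The words of a network

Let $G$ be a legal network. Take two letters $x_g,y_g$ for each vertex $g$. For each colour $c$ put
$$Z_c=\prod_{g\to_c h}(x_gy_gx_hy_h)^2\prod_{g\text{ on no edge of colour }c}(x_gy_g)^2,$$
with the factors in any fixed order. With products over $g$ now taken in increasing order, put
$$U_0(G)=\Big(\prod_g x_gy_g\,y_gx_g\Big)Z_1\cdots Z_d,\qquad U_1(G)=\Big(\prod_g y_gx_g\,y_gx_g\Big)Z_1\cdots Z_d.$$

In $U_b(G)$ each set $\{x_g,y_g\}$ is a proper bundle of value $b$. Letters belonging to different vertices are not mates, since their restriction begins with the square of a letter. So every letter is regular.

Each diagram $D_{U_b(G)}(Y)$ is isomorphic to a subdiagram of $G$, so there are no flaws. All couples have the same value, so there are no conflicts. Hence every letter of $U_b(G)$ is free.

### Three lemmas

**Lemma 4.** *Let $u$ and $\hat u=s\theta(u)s'$ be limited.*

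*(a) If $B$ is a bundle of $u$, then the letters in the images of its members form a bundle of $\hat u$, provided there are any. If $\{x,y\}$ is a couple of $u$, then each letter of $\theta(x)$ forms a couple of $\hat u$ with each letter of $\theta(y)$.*

*(b) If $x$ is regular (respectively, free) in $u$, then every letter of $\theta(x)$ is regular (respectively, free) in $\hat u$.*

*In particular, a regular or free letter remains so in every restriction containing it.*

*Proof.* Let $x$ be full in $u$ and let $a$ occur in $\theta(x)$. Since $\hat u$ is limited, $a$ occurs exactly once in $\theta(x)$, and all its occurrences in $\hat u$ come from $x$. Put $\pi(a)=x$. The $i$th occurrence of $a$ lies in the image of the $i$th occurrence of $\pi(a)$.

It follows that for distinct $a,b$ in the domain of $\pi$ there are two cases.

- If $\pi(a)=\pi(b)$, then $a,b$ are mates but not a couple.
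- Otherwise $\hat u|\{a,b\}$ is a renamed copy of $u|\{\pi(a),\pi(b)\}$.

A bundle with strands $P,Q$ is either erased or becomes a bundle with strands $\theta(P),\theta(Q)$. This proves (a). It also shows that a nonempty image of a $c$-site is a $c$-site, so regularity is preserved.

Suppose $\pi(a)$ is regular and $b$ crosses $a$. By (2), $b$ lies in the image of a site of $\pi(a)$. So $\pi(b)$ is defined, and it equals or crosses $\pi(a)$.

Now let $\pi(a)$ be free. By induction on distance, every $b$ within distance $5$ of $a$ has $\pi(b)$ defined and within distance $5$ of $\pi(a)$. All such $b$ are therefore regular. A fault containing $a$ would consist of such letters. By the two cases above, $\pi$ would map it to a fault containing $\pi(a)$. Hence $a$ is free. ∎

**Lemma 5.** *Let $z$ be a full letter that is not regular in $u$. Then $z$ is not regular in $u|Y$ for some set $Y$ consisting of $z$ and at most three other letters, at most one of which does not cross $z$.*

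*Proof.* Suppose that $z$ is regular in all these restrictions. Fix $c$, and let $Z$ consist of $z$ and the letters that $c$-cross $z$. We show that the $c$-arcs of the letters of $Z$ form a site.

By (2), in each restriction $u|Y$ under consideration the $c$-site of $z$ has letter set $Z\cap Y$. Its bundles are the classes of the relation "equal or mates" on $Z\cap Y$. Taking $Y$ to consist of $z$ and three letters of $Z$, we see that this relation is an equivalence on $Z$ with at most two classes.

*Each class $B$ is a bundle.* The letters of $B$ are pairwise mates, so all their $i$th occurrences precede all their $(i+1)$st occurrences. For $x,y\in B$ and $t\notin B$, the restriction to $\{z,x,y,t\}$ shows that no occurrence of $t$ lies between the $i$th occurrences of $x$ and $y$. Thus the $i$th occurrences form factors $B_i$. Comparing pairs gives $B_3=\dots=B_k$.

Any three letters of $B$ form a bundle in their own restriction. Therefore "not a couple" is an equivalence on $B$ with at most two classes, each occupying an interval of $B_3$. Write $B_3=PQ$ accordingly.

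Two letters from the same class have the same order in all the $B_i$. The letters of a couple have opposite orders in $B_2$ and $B_3$. Hence $B_2=QP$. Two couples in $B$ with a common letter have the same value, again by the statement about triples. So all couples in $B$ have the same value, and $B_1\in\{PQ,QP\}$. This proves that $B$ is a bundle.

Now consider the factors with indices $2c+1$ and $2c+2$ of the one or two classes. If there are two classes, their factors alternate, because $z$ $c$-crosses the letters of the other class.

Suppose an occurrence of a letter $t$ lies in a gap between these factors. Let $Y$ consist of $z$, $t$, and a letter of the other class if there is one. In $u|Y$ this occurrence lies inside the $c$-site of $z$. So $t\in Z$ and the occurrence belongs to the $c$-arc of $t$. It then lies in one of the factors, a contradiction. Thus the factors form a $c$-site.

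Since $c$ was arbitrary, $z$ is regular in $u$, contrary to the hypothesis. ∎

**Lemma 6.** *If $\{x,x'\}$ is a couple of $u$ and $x$ is not free, then $u|Y$ is rigid for some $Y\supseteq\{x,x'\}$ with $|Y|\le10$.*

*Proof.* It suffices to choose $Y$ so that $u|Y$ has at most one free letter. If $x$ lies in a fault, let $Y$ be that fault together with $x'$. Then only $x'$ can be free in $u|Y$.

Otherwise there is a crossing path with at most six vertices from $x$ to a full letter $z$ that is not regular. Let $Y$ consist of this path, the letter $x'$, and the at most three letters supplied for $z$ by Lemma 5. By Lemma 4, $z$ is not regular in $u|Y$. So neither the letters on the path nor the letters crossing $z$ are free in $u|Y$.

If $x'$ were free in $u|Y$, its mate $x$ would lie in all its sites. By (2), every letter crossing $x$ would then equal or cross $x'$. This puts $z$ within distance $5$ of $x'$, a contradiction. So only the one exceptional letter in Lemma 5 can be free. ∎

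## 4. The monoid and its identities

Let $W$ be the set of all rigid words over a fixed ten-letter alphabet. These words have length at most $10k$, and rigidity is decidable. So $W$ is finite and can be computed.

Let $w$ be a product of copies of all words of $W$, written in pairwise disjoint alphabets. Every couple of $w$ lies within one copy, so Lemma 4 shows that $w$ is rigid.

**From now on, $M$ denotes either $M(W)$ or $M(\{w\})$.** In both cases every nonzero element of $M$ is a factor of a rigid word. Also, every rigid word in at most ten letters is, after renaming, a nonzero element of $M$, and is therefore an isoterm. Since identities survive deletion of letters, we obtain:

**(3)** If $M\models u\approx v$, $|Y|\le 10$, and one of $u|Y$ and $v|Y$ is rigid, then $u|Y=v|Y$.

A *switch* of a limited word is a proper bundle $[x]$ with $x$ regular. By (2), all letters of a switch are regular, distinct switches are disjoint, and letters of distinct switches are not mates. To *reset* a switch $B$ is to rewrite $B_1,\dots,B_k$ in place according to another of its four settings. For limited words, write $u\mathrel\tau v$ if $v$ is obtained from $u$ by resetting some set of switches.

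Resetting changes the restriction to a pair only when that pair is a couple in a reset switch, and such a pair remains a couple. So resetting preserves the crossing graph, mates, couples, the relations $\to_c$, and flaws.

By (2), each bundle of a site either is a reset switch or is untouched. So sites remain sites, and the operation can be reversed. Thus $\tau$ is an equivalence relation, and $\tau$-related words have the same regular letters and the same switches. Among the conditions for being free, *only the conflicts can change*.

If $u\mathrel\tau v$, call a switch *moved* when its settings in $u$ and $v$ differ. The identity $u\approx v$ is *admissible* if $u,v$ are limited, $u\mathrel\tau v$, and all letters of the moved switches are free in both $u$ and $v$. Its *size* is the number of moved switches.

We also need the following identities, which are of the type used by Jackson and O. Sapir [6]:
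$$x^{k+1}\approx x^{k+2},\qquad xt_1xt_2\cdots xt_{k+1}\approx t_1t_2\cdots t_{k+1}x^{k+1}.\tag{B}$$

**Proposition 7.** *(a) If $u$ is limited, then $M\models u\approx v$ if and only if $u\approx v$ is admissible. In particular, every limited word is a $\tau$-term for $M$.*

*(b) The identities* (B) *and the admissible identities form a basis of $M$.*

*Proof.* (a) Suppose an admissible identity $u\approx v$ fails in $M$. Its sides contain the same letters, so the failing evaluation sends none of them to $0$ and is given by a substitution $\theta$. By symmetry, we may assume that $\theta(u)\ne\theta(v)$ and that some word $s\theta(u)s'$ is rigid.

Since $\theta(u)\ne\theta(v)$, both strands of some moved switch have nonempty images. By Lemma 4, $s\theta(u)s'$ then has a couple of two free letters. This contradicts rigidity.

Conversely, let $M\models u\approx v$ with $u$ limited. A limited word without couples is rigid. By (3), each letter therefore occurs equally often in $u$ and $v$, so $v$ is limited.

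Call a pair of letters *changed* if its restrictions in $u$ and $v$ differ. By (3), a changed pair is a couple in both words. Thus $u$ and $v$ have the same mates and the same couples. By Lemma 6 and (3), both letters of a changed pair are free in both words.

Let $\{x,y\}$ be changed. Then $[x]$ is a switch of both words. Its unordered pair of strands is the same in both, because the strands are determined by the pairs in $[x]$ that are not couples, and those pairs are unchanged. Its settings differ, so every couple in $[x]$ is changed. Hence every letter of $[x]$ is free in both words.

Reset all these switches of $u$ to their settings in $v$. The resulting word agrees with $v$ on every pair of letters, so it equals $v$. Thus $u\approx v$ is admissible.

(b) If $x$ is evaluated to $1$, the identities (B) are trivial. Otherwise both sides evaluate to $0$. So (B) holds in $M$.

Let $M\models u\approx v$. By (3), the same letters $z_1,\dots,z_j$ occur more than $k$ times in $u$ and in $v$. Let $u',v'$ be obtained by deleting them. Repeated use of (B) transforms $u$ into $u'z_1^{k+1}\cdots z_j^{k+1}$ and $v$ into $v'z_1^{k+1}\cdots z_j^{k+1}$. The identity $u'\approx v'$ holds in $M$, so it is admissible by (a). ∎

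## 5. The finite basis criterion

**Lemma 8.** *Suppose all legal strong networks have at most $m$ vertices. Then every admissible identity follows from admissible identities of size at most $m$.*

*Proof.* Let $u\approx v$ be admissible, and let $\mathcal K\neq\varnothing$ be its set of moved switches. For distinct $A,B\in\mathcal K$, write $A\Rightarrow B$ if $x\to_c y$ for some $x\in A$, $y\in B$ and $c\in L$. By (1), the choice of $x$ and $y$ does not matter.

A switch *rises* if its value is $0$ in $u$ and $1$ in $v$. It *falls* if its value is $1$ in $u$ and $0$ in $v$. Choose a nonempty set $\mathcal J\subseteq\mathcal K$ as follows.

- If some moved switch keeps its value, take that switch alone.
- Otherwise, if some switch rises, consider the digraph $\Rightarrow$ on the rising switches. Take a strongly connected component with no outgoing arrow.
- Otherwise all moved switches fall. Take a strongly connected component with no incoming arrow.

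Pick one letter from each switch in $\mathcal J$, obtaining a set $Y$. The diagram $D_u(Y)$ is a network by (2), because a site has at most two bundles. It is legal because its letters are free, and it is strong by construction. So $|\mathcal J|\le m$.

Let $u'$ be obtained from $u$ by giving the switches of $\mathcal J$ their settings in $v$. We claim that all letters of the switches in $\mathcal K$ are free in $u'$.

If not, one of them lies in a conflict of $u'$. This conflict consists of a couple $C$ of value $1$ and a couple $D$ of value $0$, with an edge of a link colour from $C$ to $D$. It is not a conflict of $u$, so one of $C,D$ lies in a switch of $\mathcal J$ that rises or falls. It is not a conflict of $v$, so one of $C,D$ lies in a switch of $\mathcal K\setminus\mathcal J$ that rises or falls.

Thus $C\subseteq A$ and $D\subseteq B$, where $A,B\in\mathcal K$ both change value, $A\Rightarrow B$, and exactly one of $A,B$ belongs to $\mathcal J$. If $A\in\mathcal J$, then both switches rise. If $B\in\mathcal J$, then both fall. Each case contradicts the choice of $\mathcal J$, and the claim follows.

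Hence $u\approx u'$ and $u'\approx v$ are admissible, of sizes $|\mathcal J|$ and $|\mathcal K|-|\mathcal J|$. Induction on the size finishes the proof. ∎

**Lemma 9.** *Every admissible identity of size at most $m$ follows from an admissible identity whose sides have length at most*
$$\ell(m)=4km(3d+1)^6+1.$$

*Proof.* Let $u\approx v$ be such an identity. Suppose a strand of a bundle in some site of $u$ has a two-letter factor $xy$. This bundle has the same strands in $v$. So $u\approx v$ is recovered, by the substitution $x\mapsto xy$, from the identity obtained by deleting $y$.

The shorter identity holds in $M$, and so it is admissible by Proposition 7. Its changed couples are changed couples of $u\approx v$. Those that came from one switch consist of mutual mates, so they still lie in one switch. Its size is therefore at most $m$.

Repeating this reduction, we may assume that every bundle of a site has at most two letters. Every site then has at most four letters, so a regular letter crosses at most $3d$ letters.

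Let $K$ be the set of letters of the moved switches, so that $|K|\le 2m$. Let $R$ and $R^+$ be the sets of letters within distance $5$ and $6$ of $K$, respectively. These sets are the same for $u$ and $v$. All letters of $R$ are regular, so
$$|R^+|\le 2m(3d+1)^6.$$

In $u$, replace each maximal nonempty interval containing no letter of $R^+$ by a new letter, using different letters for different intervals. Call the result $p$. The word $v$ differs from $u$ only by a permutation of the positions occupied by $K$. The same replacements therefore turn $v$ into a word $q$. The identity $u\approx v$ is a substitution instance of $p\approx q$, and
$$|p|=|q|\le 2k|R^+|+1\le\ell(m).$$

It remains to show that $p\approx q$ is admissible. The word $p$ is limited, its full letters are those of $R^+$, and $p|R^+=u|R^+$. A site of a letter in $R$ involves only letters of $R^+$. That site and its bundles therefore survive in $p$. So the letters of $R$ are regular in $p$.

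Every letter within distance $5$ of $K$ in $p$ belongs to $R$, and every fault of $p$ is a fault of $u$. Hence the letters of $K$ are free in $p$. The same argument applies to $q$. Finally, $q$ is obtained from $p$ by resetting the same switches as before. ∎

**Lemma 10.** *If there is a legal strong network $G$ with $n$ vertices, then every basis of $M$ contains an identity in at least $2n$ letters.*

*Proof.* The identity $U_0(G)\approx U_1(G)$ is admissible, so it has a derivation from the given basis. By Proposition 7, every word in this derivation is $\tau$-related to $U_0(G)$. Consider the first step
$$U=s\theta(p)s'\ \longrightarrow\ V=s\theta(q)s'$$
after which some switch has value $1$. All switches of $U$ have value $0$.

The identity $U\approx V$ is admissible. If $\{x_g,y_g\}$ has value $1$ in $V$, then it is moved, so its letters lie in no conflict of $V$. Hence $\{x_h,y_h\}$ has value $1$ in $V$ whenever $g\to_c h$ with $c\in L$. Since $G$ is strong, all $n$ switches have value $1$ in $V$.

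Delete from $p$ and $q$ the letters erased by $\theta$. Then $p$ is limited, so $p\approx q$ is admissible. Thus $V$ arises from $U$ by permuting letters inside the factors $\theta(B_i)$, where $B$ ranges over the moved switches of $p\approx q$.

By Lemma 4(a), the image of each such $B$ is a bundle of $U$. It therefore involves letters of only one vertex of $G$. Since all $n$ switches of $U$ are moved, $p\approx q$ has at least $n$ moved switches. So it has at least $2n$ letters. ∎

*Proof of Theorem 3.* Suppose legal strong networks have at most $m$ vertices. By Proposition 7 and Lemmas 8 and 9, a basis of $M$ is given by (B) and the admissible identities with sides of length at most $\ell(m)$. Up to renaming letters, this set is finite. If the specification is unbounded, Lemma 10 excludes a finite basis. ∎

## 6. Encoding Turing machines

We use deterministic machines with one tape, infinite to the right. A machine starts at time $0$ on the first cell of a blank tape. It never halts and never leaves the tape. It has a distinguished state $q_*$, which it visits only at positive even times.

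**Proposition 11.** *From such a machine $T$ one can compute a specification with the following property. The sizes of its legal strong networks with at least two vertices are exactly the numbers $2m(m+1)$ for which $T$ is in state $q_*$ at time $m-1$.*

The proof checks a computation by means of two mirror matchings. This device is classical in formal language theory; see Hartmanis [4] and Baker and Book [1].

*Proof.* **Step 1: tables.** A *cell symbol* consists of a tape symbol, an optional state indicating the head, and an optional mark. Let $\Gamma$ consist of the cell symbols and a separator $\#$. A *row* is a nonempty word of cell symbols followed by $\#$.

A row is *initial* if it shows an initial segment of the tape at time $0$, with only the first cell marked. A row is *final* if it contains $q_*$ and its last cell is marked.

Choose a function $f\colon\Gamma^3\to\Gamma$ that computes the next symbol of a cell from that cell and its two neighbours. It performs one step of $T$ and moves the mark one cell to the right. A neighbouring $\#$ is treated as carrying neither head nor mark, and $f(a,b,c)=\#$ exactly when $b=\#$.

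A *candidate* is a concatenation $b_1\cdots b_n$ of at least two rows, of which the first is initial and the last is final. Let $r$ be the length of its first row. Put $b_0=b_{n+1}=\#$ and $a_t=(b_{t-1},b_t,b_{t+1})$. The candidate is a *table* if
$$b_{t+r}=f(a_t)\qquad(1\le t\le n-r).\tag{4}$$

In a table with $r=m+1$, all rows have length $r$. For $i\le m$, row $i$ shows the first $m$ cells at time $i-1$, with only cell $i$ marked. Later rows would have no mark. So a table with $r=m+1$ exists exactly when $T$ is in state $q_*$ at time $m-1$. It then has length $m(m+1)$, and $r$ is even.

**Step 2: two matchings.** Call a word of the form $\texttt{[}\,\texttt{(}^{\,a}\,\texttt{)}^{\,b}\,\texttt{]}$, with $a,b\ge0$, a *bracket word*. It is *balanced* if $a=b$, and then its positions are matched in the usual nested way. Both `[` and `(` count as opening brackets, and the other two as closing brackets.

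Let $\mathcal R$ be the set of words with three parallel tracks that have the following form for some candidate.

- The data track is a word over $\Gamma^3$ beginning with $a_1\cdots a_n$.
- Track 1 is a bracket word with exactly $n$ opening brackets.
- Track 2 consists of $r$ blanks followed by a bracket word.

Track 1 identifies position $n$, and the first datum with middle entry $\#$ identifies position $r$. So $\mathcal R$ is a regular language, and an automaton for it can be computed from $T$.

Call a word of $\mathcal R$ *good* if both bracket words are balanced and the following two conditions hold.

- $(E_1)$ Positions matched on track 1 carry equal data.
- $(E_2)$ Suppose $s<s'$ are matched on track 2, and $s$ has an opening bracket on track 1. Then the middle entry of the datum at $s$ equals $f$ applied to the datum at $s'$.

A good word has length $2n$, and its position $2n+1-t$ carries $a_t$ for $t\le n$. For $1\le t\le n-r$, track 2 matches this position with position $r+t$. So $(E_2)$ is exactly (4). Conversely, every table gives a good word, since $2n-r$ is even. The lengths of good words are therefore the numbers in the proposition.

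**Step 3: labels.** Take a deterministic automaton for $\mathcal R$. Annotate each symbol of a word with the automaton's current state, the parity of the position, and a flag saying whether the position is first, inner or last.

This gives a finite set $\Lambda$ of *labels*, disjoint subsets $\Lambda_{\rm in},\Lambda_{\rm fin}\subseteq\Lambda$, and an irreflexive relation
$$H\subseteq(\Lambda\setminus\Lambda_{\rm fin})\times(\Lambda\setminus\Lambda_{\rm in}).$$
The annotated words of $\mathcal R$ are exactly the sequences of labels that start in $\Lambda_{\rm in}$, end in $\Lambda_{\rm fin}$, and have all consecutive pairs in $H$. Each $(E_j)$ is a condition on the pair of labels at two matched positions.

**Step 4: the specification.** The link colours are the labels. There are two further colours, $\alpha_1$ and $\alpha_2$. Write $g\to h$ for an edge of any link colour, and $g\,\alpha_j\,h$ for an edge of colour $\alpha_j$ from $g$ to $h$. Say that $g$ *has label* $\lambda$ if an edge of colour $\lambda$ leaves $g$. Impose the following rules, for $j=1,2$.

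1. At most one link edge leaves any vertex.
2. If the colour of $g\to h$ is not in $\Lambda_{\rm fin}$, then $g<h$.
3. If $g\to h\to h'$ have colours $\lambda,\mu$, then $(\lambda,\mu)\in H\cup(\Lambda_{\rm fin}\times\Lambda_{\rm in})$.
4. If $g\to h$, and $g,h$ have labels whose brackets on track $j$ are opening and closing respectively, then $g\,\alpha_j\,h$.
5. If $g\,\alpha_j\,h$ and $g,h$ have labels $\lambda,\mu$, then their brackets on track $j$ are `(` and `)`, or `[` and `]`, and $(\lambda,\mu)$ satisfies $(E_j)$.
6. If $g'\to g$, $g\,\alpha_j\,h$, $h\to h'$, and $g$ has a label with `(` on track $j$, then $g'\,\alpha_j\,h'$.
7. If $g\,\alpha_1\,h$, $h\to h'$, and $g$ has a label with `[` on track 1, then $h'=g$.

Each rule is a universal statement. Any violation is witnessed by a connected set of at most five vertices, counting the endpoints of the edges that supply labels. Let $\mathcal F$ list, up to isomorphism, all connected diagrams on at most five vertices that violate a rule. A network is then legal exactly when it obeys the rules.

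*A good word gives a legal strong network.* Let $\lambda_1\cdots\lambda_N$ be an annotated good word. Take vertices $g_1<\dots<g_N$ and edges $g_t\to g_{t+1}$ of colour $\lambda_t$, where $g_{N+1}=g_1$. Join the positions matched on track $j$ by edges of colour $\alpha_j$, directed from left to right.

Cyclically consecutive labels differ, so this is a network, and it is strong. Rules 1–3 hold by construction. Rules 4–6 hold because the matchings are nested and the word is good. Rule 7 applies only to $g=g_1$ and $h=g_N$, where it holds.

*A legal strong network gives a good word.* Suppose the network has at least two vertices. By rule 1, its link edges form one directed cycle through all the vertices. By rule 2, some edge has its colour in $\Lambda_{\rm fin}$.

Start at the head $g_1$ of that edge and follow the cycle to the first vertex $g_N$ whose label is in $\Lambda_{\rm fin}$. The vertices $g_1,\dots,g_N$ are distinct. By rule 3, their labels form an annotated word of $\mathcal R$.

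Fix $j$. Rule 4 joins the last opening bracket on track $j$ to the first closing bracket. Whenever a pair `(`, `)` is joined, rule 6 joins the next pair outwards. By rule 5, this process reaches `[` and `]` simultaneously, and all the joined pairs satisfy $(E_j)$. So the word is good.

In particular, $g_1\,\alpha_1\,g_N$. By rule 7, the successor of $g_N$ is $g_1$. The network therefore has exactly $N$ vertices, and $N$ is the length of a good word. ∎

## 7. Proofs of the main results

*Proof of Theorem 1.* Given $e$, construct a machine $T_e$ of the kind used in Section 6. It enumerates the $e$th recursively enumerable set without repetitions and visits $q_*$ once for each element. Inserting idle steps ensures that these visits occur at positive even times.

By Proposition 11, the resulting specification is bounded exactly when the $e$th set is finite. By Theorem 3, this holds exactly when $M(W)$, or equivalently $M(\{w\})$, is FB. The set $W$, the word $w$ and the multiplication tables are computable from $e$. So all three sets in Theorem 1 are $\Sigma^0_2$-hard.

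For the upper bound we use the following theorem of M. Sapir [12]. A finite semigroup $S$ is FB if and only if there is a finite set $\Phi$ of identities of $S$ such that every *finite* semigroup satisfying $\Phi$ lies in the variety generated by $S$.

Membership of an $n$-element semigroup in that variety is decidable. It holds exactly when the semigroup is a quotient of the free object of rank $n$, which is a computable subsemigroup of $S^{S^n}$ (see [2]). The condition on $S$ thus has the form $\exists\forall$ followed by a decidable predicate. Hence all three sets are in $\Sigma^0_2$. ∎

For the monoids $M(W)$, the theorem from [12] can be avoided. One may include in $\Phi$ the identities (B), with $k$ at least the maximum length of a word in $W$. Then $\Phi$ defines a locally finite variety, which is generated by its finite members.

*Proof of Corollary 2.* Let $U$ be an arbitrary Turing machine, started on a blank tape.

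(a) Let $T$ simulate $U$ and visit $q_*$ exactly once, after $U$ halts, if it does. The corresponding monoid $M$ is FB in either case. If $U$ halts after $h$ steps, then by Proposition 11 and Lemma 10 every basis of $M$ has an identity in more than $h$ letters. So $F(|M|)$ would be a computable bound on the halting time of $U$, which is impossible.

(b) Let $T$ visit $q_*$ infinitely often if $U$ halts, and never otherwise. Let $\Phi$ consist of (B) and the admissible identities with sides of length at most $\ell(1)$, taken up to renaming. This finite set is computable from $U$.

If $U$ does not halt, legal strong networks have at most one vertex, and the proof of Theorem 3 shows that $\Phi$ is a basis of $M$. If $U$ halts, then $M$ has no finite basis. So $\Phi$ is a basis of $M$ exactly when $U$ does not halt. ∎
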